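# A Toda theorem for the theory of the reals, and the exact complexity of games with imperfect recall

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the entire real polynomial hierarchy lies in $\mathsf{BPP}^{\mathsf{PP}^{\mathsf{PP}}}$, and hence in the third level of the counting hierarchy. The best previous bound was level $9w+17$ for $w$ quantifier blocks, and level 4 for the existential theory. We also prove a compact normal form for every level, as conjectured by Schaefer and Štefankovič. It follows that the maxmin problem and the existence of Nash equilibria in two-player zero-sum games with imperfect recall are $\exists\forall\mathbb R$-complete.

## 1. Introduction

Let $\Sigma_w\mathbb R$ be the class of languages that reduce in polynomial time to the truth of real sentences with $w$ alternating quantifier blocks, the first existential. Thus $\Sigma_1\mathbb R=\exists\mathbb R$ and $\Sigma_2\mathbb R=\exists\forall\mathbb R$. The *real polynomial hierarchy* is $\mathsf{RPH}=\bigcup_w\Sigma_w\mathbb R$. The *counting hierarchy* $\mathsf{CH}$ is the union of the levels $\mathsf C_0\mathsf P=\mathsf P$ and $\mathsf C_{k+1}\mathsf P=\mathsf{PP}^{\mathsf C_k\mathsf P}$.

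### Previous results

Gimbert, Paul and Srivathsan [GPS] connected these classes to games with imperfect recall. They showed that deciding whether the behavioural maxmin value is nonnegative lies in $\exists\forall\mathbb R$ and is hard for $\exists\mathbb R$ and $\forall\mathbb R$. Tewolde et al. [T+] showed that the existence of a Nash equilibrium lies in $\exists\forall\mathbb R$ and is $\exists\mathbb R$-hard. This leaves two questions. Do these games capture real quantifier alternation exactly? And how hard is such alternation in terms of Boolean complexity?

For decades the best upper bound on every level of $\mathsf{RPH}$ was $\mathsf{PSPACE}$ [Ca, Re]. In 2026, Andrews, Garg and Schost [AGS] placed complex feasibility in $\mathsf{CH}$. Two preprints then treated the reals. OpenAI [OA] proved $\exists\forall\mathbb R\subseteq\mathsf{CH}$, and Meiburg [Me] proved
$$\exists\mathbb R\subseteq\mathsf{BPP}^{\mathsf C_3\mathsf P}\subseteq\mathsf C_4\mathsf P,\qquad \Sigma_w\mathbb R\subseteq\mathsf C_{9w+17}\mathsf P .$$

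For Boolean quantifiers, Toda's theorem $\mathsf{PH}\subseteq\mathsf P^{\mathsf{PP}}$ [To] gives a bound independent of the number of alternations. Basu and Zell [BZ] proved an analogue in the Blum–Shub–Smale model, but its oracle computes Betti numbers and it gives no bound in $\mathsf{CH}$.

### New results

**Theorem 1.** $\mathsf{RPH}\subseteq\mathsf{BPP}^{\mathsf C_2\mathsf P}\subseteq\mathsf C_3\mathsf P$.

The level does not depend on $w$, and it is lower than the previous bound for $w=1$. In particular, $\mathsf{RPH}$ is strictly smaller than $\mathsf{CH}$ unless $\mathsf{CH}$ collapses to its third level. As in Toda's theorem, the exponent of the running time depends on $w$.

**Theorem 2.** Fix $w\ge1$. Given a rational polynomial $f$ of degree at most 4 as a list of monomials, it is $\Sigma_w\mathbb R$-complete to decide whether
$$\max_{x_1\in[-1,1]^n}\ \min_{x_2\in[-1,1]^n}\ \max_{x_3\in[-1,1]^n}\cdots\ f(x_1,\dots,x_w)>0 .$$
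Hardness holds under the promise that this value is nonzero.

Thus closed bounded domains and strict inequalities suffice at every level. This is the bounded-closed conjecture of Schaefer and Štefankovič [SŠ, §1], where it is known for $w\le2$.

**Corollary 3.** For two-player zero-sum extensive-form games with imperfect recall and behavioural strategies, the following problems are $\exists\forall\mathbb R$-complete and lie in $\mathsf{BPP}^{\mathsf C_2\mathsf P}$:

1. deciding whether the maxmin value is nonnegative;
2. deciding whether a Nash equilibrium exists.

### Method and credit

Theorem 1 rests on two new ideas.

- The value of a polynomial game with boundedly many rounds is a critical value of a single polynomial of polynomial size. This lets us restrict *all* quantifiers, in polynomial time, to the roots of one explicit system (§4).
- A complex root is real exactly when its ranks in two conjugate generic directions agree. Real roots can therefore be selected by a sum, and the whole quantifier prefix becomes one sum of products (§6).

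Several tools come from earlier work. Formal homotopies were used for counting-hierarchy bounds in [AGS]. Meiburg [Me] uses sextic regularization, Newton iteration along a homotopy, modular products, hashed half-plane ranks of real roots, and randomized sign reconstruction. Lemmas 7 and 9–11 are variants of those tools, and we prove them in full. The Chinese remainder method goes back to [HAB, ABKM]. The use of Łojasiewicz-type bounds to normalize formulas follows [SŠ].

## 2. Conventions and standard tools

Fix $w$. "Poly" means polynomial in the input length, with a polynomial that may depend on $w$. "Exponential" means at most $2^{\mathrm{poly}}$. All constructions run in polynomial time.

A *circuit* is an arithmetic circuit with gates $+,-,\times$ and rational constants. A circuit of poly size computes a polynomial of exponential degree and exponential coefficient length. Put
$$\varepsilon_q=2^{-2^q}.$$
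Both $\varepsilon_q$ and $1/\varepsilon_q$ have circuits of size $O(q)$. The subscript $q$ will always be poly.

Polynomials in formulas may be given by circuits. By introducing auxiliary variables, any quantifier-free $\varphi(x)$ can be rewritten as $\exists y\,F(x,y)=0$, where $F$ is a sum of squares of explicit quadratics (see [SŠ]). We call this the *Tseitin form*.

A formula is *short* if it has poly size and its number of quantifier blocks is bounded in terms of $w$. A conjunction or disjunction of poly many short formulas is short, since corresponding blocks can be merged. We use effective quantifier elimination [BPR, Theorem 14.16] in the following form:

> A short formula is equivalent to a quantifier-free formula whose polynomials have integer coefficients, exponential degree and exponential coefficient length.

We use only these bounds and never run the elimination. They have the following standard consequences.

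**Lemma 4.** Let $X\subseteq\mathbb R^n$ be defined by a short formula. There is $q_0=\mathrm{poly}$, computable from the size of the formula, such that for all $q\ge q_0$:

(a) If $n=1$, each of the four intervals $\pm(0,\varepsilon_q]$ and $\pm[1/\varepsilon_q,\infty)$ is contained in $X$ or disjoint from $X$.

(b) If $X$ has empty interior, then $(\varepsilon_q,\varepsilon_{2q},\dots,\varepsilon_{nq})\notin X$.

*Proof.* Eliminate quantifiers. Membership in $X$ is locally constant away from the zeros of the resulting nonzero polynomials $P$. Part (a) follows from Cauchy's root bounds.

For (b), put $B=2^q$. The point is $(t,t^B,\dots,t^{B^{n-1}})$ at $t=\varepsilon_q$. If $B>\deg P$, this substitution turns $P$ into a univariate polynomial with the same nonzero coefficients. By Cauchy's bound it does not vanish at $\varepsilon_q$. So if the point were in $X$, it would be an interior point. ∎

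By (a), a short property that holds for all sufficiently small positive numbers holds at $\varepsilon_q$. One that holds for all sufficiently large numbers holds at $1/\varepsilon_q$. The nonzero elements of a finite set defined by a short formula have modulus strictly between $\varepsilon_q$ and $1/\varepsilon_q$.

## 3. Sentences as games on cubes

A *$k$-round function*, for $k\le w$, is a function
$$G(x)=\operatorname*{opt}_{z_1}\cdots\operatorname*{opt}_{z_k}f(x,z_1,\dots,z_k).$$
Here $f$ is a circuit, each $z_i$ ranges over a cube $[-1,1]^{n_i}$, and the operators alternate between max and min. Other closed intervals are allowed through affine reparametrization. The function $G$ is continuous, and its graph is defined by a short formula.

**Proposition 5.** From a $\Sigma_w$ sentence $\Phi$ one can compute a circuit $f$ and a number $\gamma=\varepsilon_q$ such that the $w$-round value $v=\max\min\cdots f$ satisfies $v>\gamma$ if $\Phi$ is true, and $v<-\gamma$ if $\Phi$ is false.

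*Proof.* Say that $G(x,r)$ *represents* a formula $\psi(x)$ if, for all real $x$,
$$\psi(x)\iff\exists r\in(0,1]:\ G(x,r)\ge0 .$$
Using the Tseitin form, write $\Phi$ as $\exists y_1\neg\exists y_2\neg\cdots\neg\exists y_w\,(F=0)$ with $F\ge0$. The 0-round function $-F$ represents $F=0$. We work outwards.

*Existential quantifiers.* If $G(x,y,r)$ represents $\psi(x,y)$, then $\exists y\,\psi$ is represented by
$$G'(x,\rho)=\max_{z\in[-1,1]^n,\ r\in[\rho,1]}\ \rho^d\,G(x,z/\rho,r).$$
Indeed, the ranges of $(z/\rho,r)$ exhaust $\mathbb R^n\times(0,1]$ as $\rho\to0$. To choose $d$, write each gate of the underlying circuit as a numerator over a power of $\rho$, and let $\rho^d$ be the denominator of the output. This positive factor commutes with max and min, so $G'$ is again given by a division-free circuit.

*Negation.* Suppose $G(x,r)$ represents $\psi(x)$. Let $D$ be an exponential bound on the degrees in a quantifier-free description of the graph of $G$. We claim that $\neg\psi$ is represented by
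$$G'(x,\rho)=\min_{r\in[0,1]}\big(-G(x,r)-\rho r^D\big).$$
If $G'(x,\rho)\ge0$ for some $\rho>0$, then $G(x,\cdot)<0$ on $(0,1]$, so $\psi(x)$ is false.

Conversely, fix $x$ such that $g(r)=G(x,r)$ is negative on $(0,1]$. Specialize the polynomials of the description at $x$, and discard those that become identically zero. The graph of $g$ has empty interior in the plane. Hence each of its points is a zero of one of the remaining polynomials $P(r,t)$.

Divide each $P$ by the largest power of $t$ dividing it. Now $P(r,0)\not\equiv0$, and for every $r\in(0,1]$ some $P$ still vanishes at $(r,g(r))$. There are finitely many $P$, and $g$ is bounded on $[0,1]$. So there are $c,C>0$ such that, for all small $r>0$ and the corresponding $P$,
$$c\,r^D\le|P(r,0)|=|P(r,0)-P(r,g(r))|\le C|g(r)| .$$
On the rest of $(0,1]$, the function $-g$ has a positive lower bound by compactness. Also $-g(0)\ge0$ by continuity. Hence $-g(r)\ge\rho r^D$ on $[0,1]$ for some $\rho\in(0,1]$, which proves the claim.

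*Counting rounds.* Negation is applied only to functions that begin with max. Then $-G$ begins with min, and the new minimum merges with it. So $\Phi$ is represented by a $w$-round function $G(r)$ that begins with max.

By Lemma 4(a), $\Phi$ holds if and only if $v_0=\max_{r\in[\varepsilon_q,1]}G(r)\ge0$, for a suitable $q$. This is still a $w$-round value. By the same lemma, $v_0=0$ or $|v_0|>\varepsilon_{q'}$. Adding $\varepsilon_{q'}$ to the payoff gives a nonzero value $v$ of the required sign. One more application of the lemma gives $\gamma$. ∎

### Proof of Theorem 2

The value is positive exactly when $\exists x_1\forall x_2\cdots f>0$ holds over the cubes. This gives membership in $\Sigma_w\mathbb R$. For hardness, we replace the circuit of Proposition 5 by a quartic.

First represent each gate by a pair $(a,d)$ with value $a/d$, where $d$ is a positive constant. Start from pairs in $[-1,1]^2$. Use $(aa',dd')$ for products and $((ad'\pm a'd)/2,\ dd'/2)$ for sums and differences. The output numerator is a positive constant multiple of $f$.

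We may therefore assume that $f$ is computed from inputs and constants in $[-1,1]$ by $s$ gates of the forms $ab$ and $(a\pm b)/2$. Choose a new $\gamma=\varepsilon_q<|v|$ by Lemma 4(a), and then $m=\mathrm{poly}$ with $\varepsilon_m\le2^{-s}\gamma$.

Suppose the last round is a minimum. Otherwise, apply the construction below to $-f$ and negate the result. Add to the last block a variable $g_\nu\in[-1,1]$ for each gate $\nu$, and variables $\delta_0,\dots,\delta_m\in[-1,1]$. Let $S$ be the sum of the squared residuals of the gate equations and of the equations $\delta_0=1/8$ and $\delta_{i+1}=\delta_i^2$. Put
$$f^*=17S+\delta_m^2\,g_{\mathrm{out}} .$$
This polynomial has degree at most 4.

If $f(x)<0$, solving all the equations exactly gives $f^*<0$. We claim that if $f(x)\ge\gamma$, then $f^*>0$ for all $g$ and $\delta$. This is clear if $S=0$, and also if $S>0$ and $g_{\mathrm{out}}\ge0$.

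So assume $g_{\mathrm{out}}<0$, and put $e=\sqrt S$. Every residual has absolute value at most $e$, and every gate is 2-Lipschitz in the maximum norm. Hence $\gamma<|g_{\mathrm{out}}-f(x)|\le2^se$, so $e>\varepsilon_m$. The numbers $b_i=2|\delta_i|$ satisfy
$$b_0\le\max(1/2,4e),\qquad b_{i+1}\le\max(b_i^2,4e).$$
If $4e\le1$, induction gives $b_m\le\max(\varepsilon_m,4e)=4e$. If $4e>1$, then $|\delta_m|\le4e$ trivially. In both cases $\delta_m^2\le16S$, so $f^*\ge S>0$. This proves the claim.

If $v>\gamma$, the maximizer can force $f\ge\gamma$, and hence $f^*>0$. If $v<-\gamma$, the minimizer can force $f\le-\gamma$, and hence $f^*<0$. All optima are attained, so the value of $f^*$ is nonzero and has the sign of $v$. ∎

### Proof of Corollary 3

Membership in $\exists\forall\mathbb R$ is shown in [GPS, T+]. The counting bound will follow from Theorem 1.

Every explicit polynomial of bounded degree on a cube $[0,1]^k$ is the payoff of a game of polynomial size, by the construction of [GPS]. Chance picks a monomial uniformly. Play then passes through one continue-or-stop node for each factor of that monomial, and all nodes of one variable form an information set. Stopping pays 0. Reaching the end pays the coefficient times the number of monomials. Each variable may be assigned to either player. So Theorem 2 with $w=2$, rescaled to $[0,1]$, proves hardness of the first problem.

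For the second problem we use the exit gadget of [T+]. Let $v\le\bar v$ be the maxmin and minmax values of $f(x,y)$. Consider the payoff
$$c\,\big(f(x,y)+(x'-y')^2\big),$$
where Max controls $x,x'$ and Min controls $y,y',c$, with all coordinates in $[0,1]$. Its maxmin value is $\min(0,v)$ and its minmax value is $\min(0,\bar v+1/4)$. An equilibrium exists exactly when these agree, that is, when $v\ge0$. ∎

## 4. Finite sets of moves for all rounds

A set $X\subset\mathbb R$ is *thin* if it is finite and is given by a short *existential* formula.

A *monic system* $E$ is a system of equations
$$u_k^5=g_k(u_1,\dots,u_m)\qquad(1\le k\le m),$$
where the $g_k$ are circuits computing polynomials of total degree at most 4. The leading monomials $u_k^5$ are pairwise coprime, so the equations form a Gröbner basis. The quotient algebra has basis $\{u^\alpha:\alpha\in\{0,\dots,4\}^m\}$. Hence $E$ has exactly $5^m$ complex solutions, counted with multiplicity.

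Let $X(E)$ be the set of real numbers in $[-1,1]$ that occur as the first coordinate of a complex solution. Splitting the variables into real and imaginary parts shows that $X(E)$ is thin.

The next lemma is the reason that alternation costs no counting levels.

**Lemma 6.** Given a $k$-round function $G(a)$ with $1\le k\le w$, one can compute a short existential formula $\mathrm{Crit}(a;c)$ with the following property. For every real vector $a$, the set $\{c:\mathrm{Crit}(a;c)\}$ is finite and contains $G(a)$.

*Proof.* Pad all blocks to length $n$. Fix $a$ and put
$$g(\phi_1,\dots,\phi_k)=f(a,\sin\phi_1,\dots,\sin\phi_k),$$
where $\phi_i\in\mathbb R^n$ and the sine is taken coordinatewise. Then $G(a)$ is the value of the game with payoff $g$ and unconstrained moves.

Take the complete $(kn+1)$-ary tree of depth $k$, which has poly size. Attach a vector $\phi_\nu\in\mathbb R^n$ to each non-root node $\nu$. Let $x_\nu$ be the concatenation of the vectors on the path to $\nu$. Attach real weights $\kappa_l$ with sum 1 to the leaves $l$, and put
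$$L=\sum_l\kappa_l\,g(x_l).$$
Let $\mathrm{Crit}(a;c)$ assert that there are such vectors and weights with
$$g(x_l)=c\ \text{ for every leaf } l,\qquad \partial L/\partial\phi_\nu=0\ \text{ for every non-root node }\nu. \tag{1}$$
Written in terms of the sines and cosines, this is a short existential formula.

The function $L$ is a polynomial on a product of circles and the hyperplane $\sum\kappa_l=1$. Conditions (1) make $c$ a critical value of $L$. By the semialgebraic Sard theorem [BCR, §9.6], there are finitely many such values.

It remains to satisfy (1) with $c=G(a)$. We use Clarke's generalized gradient $\partial U(x)$ of a Lipschitz function $U$, with the following standard properties [Cl, §§2.1–2.5].

- It is the convex hull of the limits of gradients at differentiability points tending to $x$.
- Its graph is closed.
- It contains every $p$ such that $U(x')\le U(x)+p\cdot(x'-x)+o(|x'-x|)$, and likewise with $\ge$.

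Let $U_i$ be the value of the game after $i$ moves, so that $U_k=g$ and $U_0=c$. These functions are Lipschitz and periodic. We claim that
$$\partial U_{i-1}(x)\subseteq\operatorname{conv}\big\{p:\ \exists y\ \ U_i(x,y)=U_{i-1}(x),\ \ (p,0)\in\partial U_i(x,y)\big\}. \tag{2}$$

Suppose first that $U_{i-1}$ has gradient $p$ at $x$, and let $y\in[0,2\pi]^n$ be an optimal move. The difference $U_i(x',y')-U_{i-1}(x')$ never changes sign, and it vanishes at $(x,y)$. The third property gives $(p,0)\in\partial U_i(x,y)$, whether the round is a maximum or a minimum. Now pass to limits, using compactness of $[0,2\pi]^n$ and the closed graph, and take convex hulls. This proves (2). For $i=1$ the vectors $x$ and $p$ are empty, and the same argument applies.

We now label the tree from the root down. At a node $\nu$ of depth $i$ we maintain $U_i(x_\nu)=c$ and a vector $p_\nu\in\partial U_i(x_\nu)$. At the root, $p_\nu$ is empty. By (2) and Carathéodory's theorem, we can give the children $\nu'$ of $\nu$ optimal moves $\phi_{\nu'}$, vectors $p_{\nu'}=(p'_{\nu'},0)$, and convex weights $t_{\nu'}$ such that
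$$\sum_{\nu'}t_{\nu'}p'_{\nu'}=p_\nu .$$

Let $\kappa_\nu$ be the product of the weights on the path to $\nu$. At a leaf, $p_l=\nabla g(x_l)$. By upward induction, every node $\nu$ of depth $i$ satisfies
$$\sum_{l\text{ below }\nu}\kappa_l\,\nabla_{\phi_1,\dots,\phi_i}\,g(x_l)=\kappa_\nu p_\nu .$$
The last block on the left is $\partial L/\partial\phi_\nu$, and the last block on the right is 0. This proves (1). ∎

**Lemma 7.** Given a thin set $X\subset[-1,1]$ and $\eta=\varepsilon_q$, one can compute a monic system $E$ such that every point of $X$ is within $2\eta$ of $X(E)$.

*Proof.* Put $X'=(1-\eta)X$. By the Tseitin form, $X'=\{u_1:u\in\mathbb R^m,\ F(u)=0\}$ for some $F\ge0$ of degree at most 4. The critical points of $J_M=6MF+\sum_ku_k^6$ satisfy the monic system
$$E_M:\qquad u_k^5=-M\,\partial_kF(u).$$

Fix $x\in X'$ and a zero $u^*$ of $F$ with $u_1^*=x$. Put $c=\sum_k(u_k^*)^6$. Choose $0<\eta_0\le\eta$ such that $[x-\eta_0,x+\eta_0]$ contains no other point of $X'$.

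For $M>0$, the function $J_M$ attains a minimum on the slab $|u_1-x|\le\eta_0$. Comparison with $u^*$ shows that a minimizer satisfies $\sum u_k^6\le c$ and $F\le c/(6M)$. On the compact set $\{|u_1-x|=\eta_0,\ \sum u_k^6\le c\}$, the function $F$ has a positive lower bound. So for large $M$ the minimizer is interior, and it solves $E_M$.

Thus, for all large $M$, every $x\in X'$ is within $\eta$ of the first coordinate of a real solution of $E_M$. This is a short property of $M$, so it holds at $M=1/\varepsilon_{q'}$ for a suitable $q'$. These first coordinates lie in $[-1,1]$, and the lemma follows. ∎

**Proposition 8.** From a $\Sigma_w$ sentence $\Phi$ one can compute a circuit $f$ and monic systems $E_1,\dots,E_w$ such that, with $X_i=X(E_i)$,
$$\Phi\iff\exists x_1\in X_1^n\ \forall x_2\in X_2^n\ \cdots\ f(x_1,\dots,x_w)>0. \tag{3}$$

*Proof.* Take $f,v,\gamma$ from Proposition 5, and pad all blocks to length $n$. Let $V_i(x_1,\dots,x_i)$ be the value after $i$ moves. For a suitable $\Lambda=1/\varepsilon_q$, the function $f$ is $\Lambda$-Lipschitz on the cube in the maximum norm, and therefore so is each $V_i$. Choose $\eta=\varepsilon_{q'}$ with $(3\Lambda+2)\eta\le\gamma/(2w)$.

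We construct $E_1,\dots,E_w$ in order, with the following property.

(∗) For each $a\in A:=X_1^n\times\dots\times X_{i-1}^n$, some $x\in X_i^n$ satisfies $|V_i(a,x)-V_{i-1}(a)|\le\gamma/(2w)$.

Assume round $i$ is a maximum; otherwise negate $f$. Define
$$W(a,p)=\max_{x\in[-1,1]^n}\big(V_i(a,x)+p\cdot x\big).$$
This is a $(w-i+1)$-round function with payoff $f+p\cdot x_i$. It is convex in $p$ and 1-Lipschitz in each coordinate of $p$.

Consider the set of $p$ at which some $W(a,\cdot)$, with $a\in A$, lacks a partial derivative. It is defined by a short formula. It has measure zero, because $A$ is finite and convex functions are differentiable almost everywhere. Lemma 4(b) gives an explicit $p$ outside this set with $\|p\|_1\le\eta$. Fix this $p$.

Any maximizer $x(a)$ in the definition of $W(a,p)$ is a subgradient of $W(a,\cdot)$ at $p$. So its coordinates are the partial derivatives there. Hence, for all small $h>0$, all $a\in A$ and all $k\le n$,
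$$\left|\frac{W(a,p+he_k)-W(a,p)}h-x(a)_k\right|\le\eta .$$
This is a short property of $h$, so Lemma 4(a) gives an explicit $h$ that satisfies it.

Apply Lemma 6 to $W$, and put
$$X=[-1,1]\cap\Big\{\frac{c'-c}h:\ a\in A,\ k\le n,\ \mathrm{Crit}(a,p;c),\ \mathrm{Crit}(a,p+he_k;c')\Big\}.$$
This set is thin, because $X_1,\dots,X_{i-1}$ are thin. It contains all the difference quotients above. Let $E_i$ be the system that Lemma 7 gives for $X$.

For each $a\in A$, some $x\in X_i^n$ is then within $3\eta$ of $x(a)$. Therefore
$$V_{i-1}(a)\ge V_i(a,x)\ge V_i(a,x(a))-3\Lambda\eta\ge V_{i-1}(a)-2\eta-3\Lambda\eta .$$
This proves (∗). There are only $w$ stages, so all sizes remain poly.

By (∗) and backward induction, restricting each round $i$ to $X_i^n$ changes the value by at most $\gamma/2$. So the sign of the value is unchanged, which is (3). ∎

## 5. Sums of products

A *ΣΠ expression* is a polynomial given in the form
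$$P(Y)=\sum_{a\in\{0,1\}^\ell}\ [T^{e(a)}]\prod_{b\in\{0,1\}^\ell}C_{a,b}(T,Y).$$
Here $\ell$ is poly, $T$ is a tuple of poly many auxiliary variables, and $[T^e]$ extracts a coefficient. The exponent vector $e(a)$, in binary, and the arithmetic circuit $C_{a,b}$ are output by a given Boolean circuit of poly size. There may be exponentially many variables $Y$, named by binary strings, although each $C_{a,b}$ reads only poly many. If there are no variables $Y$, we call $P$ a *ΣΠ number*.

Padding by zeros and ones lets us restrict $a$ and $b$ to efficiently recognizable sets. These expressions are closed under uniformly indexed exponential sums. They are also closed under products of poly many factors: give the factors disjoint auxiliary variables and expand the product of the sums.

**Lemma 9.** Deciding whether a ΣΠ number is positive is in $\mathsf{BPP}^{\mathsf C_2\mathsf P}$.

*Proof.* *Normalization.* Write $C_{a,b}=C'_{a,b}/d_{a,b}$, where $C'_{a,b}$ has integer constants and $d_{a,b}$ is a positive integer given by a circuit. Multiply the number by $\prod_{a,b}d_{a,b}$. The product in summand $a$ becomes $\prod_bC'_{a,b}\prod_{a'\ne a,\,b}d_{a',b}$. So we may assume that all constants are integers.

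Replacing the resulting integer $Z$ by $2Z-1$ preserves positivity and ensures $Z\ne0$. A Kronecker substitution reduces $T$ to one variable. We now have
$$Z=\sum_a[T^{e(a)}]P_a,\qquad P_a=\prod_bC_{a,b}\in\mathbb Z[T].$$
We know an exponential $D$ with $\deg P_a<D$, $e(a)<D$ and $|Z|<2^D$. Let $M_x$ be the product of the primes in $(D+1,x]$. By Chebyshev's estimates, there is an exponential $B$ with $M_B\ge2^{D+1}$.

*Fractional parts.* Let $M=M_xp'$, where $x\le B$ and $p'>B$ is a prime of poly length. We show that $Z/M\bmod1$ can be approximated to poly many bits in $\mathsf{FP}^{\mathsf C_2\mathsf P}$.

For each prime $p\mid M$ we have $p-1>D$, so
$$Z\equiv-\sum_a\sum_{t=1}^{p-1}t^{-e(a)}P_a(t)\pmod p .$$
Let $r(p,a,t)\in[0,p)$ be the residue of $-(M/p)^{-1}t^{-e(a)}P_a(t)$ modulo $p$. The Chinese remainder theorem gives
$$\frac ZM\equiv\sum_{p\mid M}\sum_a\sum_{t=1}^{p-1}\frac{r(p,a,t)}p\pmod 1. \tag{4}$$

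Both $M/p$ and $P_a(t)$ are products of exponentially many polynomial-time computable residues modulo $p$. Such a product can be computed in $\mathsf{FP}^{\#\mathsf P}$ as follows. Use an $\mathsf{NP}$ oracle to detect a zero factor, to factor $p-1$, and to find a generator $g$ of $\mathbb F_p^*$. If all factors $c_b$ are nonzero, the sum of their discrete logarithms is the number of triples $(b,j,k)$ with $0\le k<j\le p-2$ and $g^j=c_b$. This is a $\#\mathsf P$ quantity.

Hence $r\in\mathsf{FP}^{\#\mathsf P}$. There are exponentially many fractions in (4), so it suffices to truncate each to poly many bits. The scaled sum of the truncations is a $\#\mathsf P^{\#\mathsf P}$ function, and hence lies in $\mathsf{FP}^{\mathsf C_2\mathsf P}$.

*A test for size.* Given $x$, choose a random prime $p'\in(B,B']$. Estimate the distance from $Z/(M_xp')$ to the nearest integer, with error at most $0.05/p'$. Accept if the estimate is at most $0.35/p'$.

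If $|Z|\le M_x/4$, the test accepts. Suppose instead that $|Z|\ge M_x/2$ and the test accepts. Then $Z\equiv r_0\pmod{M_xp'}$ for an integer $r_0$ with $|r_0|\le0.4M_x$. This integer is determined by $Z\bmod M_x$, so it does not depend on $p'$. Since $0<|Z-r_0|<2^{D+1}$, at most $D+1$ primes $p'$ divide $Z-r_0$. A large enough exponential $B'$ makes this event exponentially unlikely.

So, with high probability, acceptance implies $|Z|<M_x/2$ and rejection implies $|Z|>M_x/4$.

*The sign.* We know that $M_{D+1}/4<|Z|<M_B/2$. Binary search with the test finds an $x$ such that $M_{x-1}/4<|Z|<M_x/2$. For any prime $p'\in(B,B']$ we then have
$$\frac1{4Bp'}<\frac{|Z|}{M_xp'}<\frac14 .$$
Approximating $Z/(M_xp')\bmod1$ within $1/(8Bp')$ reveals the sign of $Z$. ∎

**Lemma 10.** Let $\zeta_1,\dots,\zeta_N\in\mathbb C^m$ be the solutions of a monic system, listed with multiplicity. Let $P(Y_1,\dots,Y_N)$ be a ΣΠ expression that, as a polynomial, is invariant under permutations of the vector variables $Y_j$. Then one can compute a ΣΠ number equal to $P(\zeta_1,\dots,\zeta_N)$.

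*Proof.* Let $h(z)=z(z-1)(z-2)(z-3)(z-4)$, and put
$$H_k(t,u)=(1-t)h(u_k)+t\big(u_k^5-g_k(u)\big).$$
For every complex $t$, the equations $H_k=0$ have leading terms $u_k^5$. Let $\pi(t)$ be the value of $P$ on their $N$ solutions. We want $\pi(1)$.

In characteristic zero, an invariant polynomial is a polynomial in the power sums $\sum_jY_j^\alpha$. On the solutions, such a power sum equals the trace of multiplication by $u^\alpha$ in the quotient algebra. In the monomial basis, the matrix of this map has entries in $\mathbb Q[t]$. Hence $\pi\in\mathbb Q[t]$.

The equation for a coordinate of largest modulus shows that all solutions are $O(|t|)$ as $t\to\infty$. Thus $\deg\pi\le\deg P<K$, for a known exponential $K$.

At $t=0$ the solutions are the points $j\in\{0,\dots,4\}^m$, and the Jacobian $J=\partial H/\partial u$ is invertible at each of them. They extend to convergent power series $\xi_j(t)$, which give all $N$ solutions for small $t$. So $\pi(t)=P((\xi_j(t))_j)$ as power series.

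Start from $u=j$ and $R=J(0,j)^{-1}$, and iterate the division-free Newton step
$$u'=u-R\,H(t,u),\qquad R'=2R-R\,J(t,u')\,R .$$
Suppose $u\equiv\xi_j$ and $RJ(t,\xi_j)\equiv I$ modulo $t^k$. Then, modulo $t^{2k}$,
$$u'-\xi_j\equiv\big(I-RJ(t,\xi_j)\big)(u-\xi_j)\equiv0,\qquad I-R'J(t,\xi_j)\equiv\big(I-RJ(t,\xi_j)\big)^2\equiv0 .$$
After $\lceil\log_2K\rceil$ steps we have a circuit $\tilde\xi_j(t)$ congruent to $\xi_j$ modulo $t^K$. It can be constructed from $j$ in polynomial time. Therefore
$$\pi(1)=\sum_{k<K}[t^k]\,P\big((\tilde\xi_j(t))_j\big).$$
Each circuit $C_{a,b}$ reads only poly many $Y_j$, so it still has poly size after this substitution. With $t$ as one more auxiliary variable, the right side is a ΣΠ number. ∎

We write $[\mathcal A]$ for the 0–1 truth value of a statement $\mathcal A$.

**Lemma 11.** Given $k,\mu\ge1$ in unary, one can compute circuits $A(z),B(z)$ such that
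$$B(z)\ne0,\qquad\big|A(z)/B(z)-[\operatorname{Re}z>0]\big|\le2^{-\mu}$$
for $z=0$ and for every $z$ in
$$\Omega_k=\{z\in\mathbb C:\ \varepsilon_k\le|z|\le1/\varepsilon_k,\ \ |\operatorname{Re}z|\ge2^{-k}|z|\}.$$

*Proof.* The map $z\mapsto z-\varepsilon_{k+2}$ sends $\Omega_k\cup\{0\}$ into $\Omega_{k+2}$ and preserves $[\operatorname{Re}z>0]$. So it suffices to treat $\Omega_k$. We use a scaled Newton iteration for the sign function.

The cone $\Gamma=\{z\ne0:\operatorname{Re}z\ge2^{-k}|z|\}$ is closed under addition, inversion and positive scaling. Put $L_j=2^j+2k$. If $z\in\Gamma$ and $|\log_2|z||\le L_j$ with $j\ge1$, then
$$2^{1-k}\le\operatorname{Re}(z+1/z)\le|z+1/z|\le2^{L_j+1}.$$
So $z'=2^{-L_j/2-1}(z+1/z)$ lies in $\Gamma$ and satisfies $|\log_2|z'||\le L_j/2+k=L_{j-1}$.

Apply these steps for $j=k,\dots,1$. We obtain an odd rational function $y(z)$. For $z\in\Gamma\cap\Omega_k$ it satisfies $y\in\Gamma$ and $|\log_2|y||\le2k+1$. Hence
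$$1-\left|\frac{1-y}{1+y}\right|^2=\frac{4\operatorname{Re}y}{|1+y|^2}\ge2^{-3k-1}.$$
With $K=2^{3k+2}(\mu+1)$, this gives $|(1-y)/(1+y)|^K\le2^{-\mu-1}$. So
$$\frac{(1+y)^K}{(1+y)^K+(1-y)^K}$$
is within $2^{-\mu}$ of 1. Replacing $z$ by $-z$ replaces this quantity by one minus itself, which handles the other half of $\Omega_k$.

To obtain $A$ and $B$, carry numerators and denominators separately and compute powers by repeated squaring. No denominator vanishes on $\Omega_k$. ∎

## 6. Proof of Theorem 1

We reduce (3), by a randomized polynomial-time reduction, to the positivity of a single ΣΠ number.

Write $E_1,\dots,E_w$ on disjoint variables. Their union is a monic system. Let $\zeta_1,\dots,\zeta_N$ be its solutions, with multiplicity. Complex conjugation permutes this list. Let $y_{ij}$ be the coordinate of $\zeta_j$ belonging to the first variable of $E_i$. Then
$$X_i=\{y_{ij}:j\le N\}\cap[-1,1].$$

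### Step 1. A generic direction

Consider the following exponentially many quantities, for all choices of the indices:
$$y_{ij}-y_{ij'},\qquad y_{ij}^2-1,\qquad f_{\mathbf j}:=f\big((y_{i,j_{ik}})_{i\le w,\,k\le n}\big). \tag{5}$$
Here $\mathbf j=(j_{ik})\in\{1,\dots,N\}^{wn}$. Let $U$ be the set of their nonzero values. It is closed under conjugation. The set $\{|u|:u\in U\}$ is thin, so it lies between $\varepsilon_q$ and $1/\varepsilon_q$ for a suitable $q$.

Take an exponential integer $\Theta\ge100|U|+1$. Choose $\theta\in\{1,\dots,\Theta\}$ uniformly, and put $\lambda=1+\theta\sqrt{-1}$. With probability at least $0.99$,
$$|\operatorname{Re}(\lambda u)|\ge|u|/(5\Theta)\qquad\text{for all }u\in U. \tag{6}$$
Indeed, suppose two values of $\theta$ both violate (6) for $u=a+b\sqrt{-1}$. Since $\operatorname{Re}(\lambda u)=a-\theta b$, we get $|b|<2|u|/(5\Theta)$ and $|a|<(1+2\Theta)|u|/(5\Theta)$. This contradicts $|u|\le|a|+|b|$. So each $u$ excludes at most one $\theta$. From now on, assume (6).

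A *test* is one of the indexed quantities (5) multiplied by one of $\pm\lambda,\pm\bar\lambda$. It is *positive* if its real part is positive. By (6), all test values lie in $\Omega_{k_0}\cup\{0\}$ for some known $k_0=\mathrm{poly}$.

An *atom* is a bit of the form
$$\langle S,c\rangle=[\text{exactly }c\text{ tests in }S\text{ are positive}],$$
where $S$ is an efficiently recognizable set of at most $N$ tests.

### Step 2. Names for the real roots

Define the rank of $y_{ij}$ in direction $\kappa$ by
$$R_\kappa(i,j)=\#\{j':\operatorname{Re}\big(\kappa(y_{ij}-y_{ij'})\big)>0\}.$$

**Lemma 12.**

(a) $R_\lambda(i,j)=R_\lambda(i,j')$ if and only if $y_{ij}=y_{ij'}$.

(b) The value $y_{ij}$ occurs exactly $N-R_\lambda(i,j)-R_{-\lambda}(i,j)$ times among $y_{i1},\dots,y_{iN}$.

(c) $y_{ij}$ is real if and only if $R_\lambda(i,j)=R_{\bar\lambda}(i,j)$.

*Proof.* By (6), the map $y\mapsto\operatorname{Re}(\lambda y)$ is injective on the distinct values among $y_{i1},\dots,y_{iN}$. This gives (a) and (b).

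For (c), choose $j^*$ with $y_{ij^*}=\overline{y_{ij}}$. Conjugation permutes the list, so $R_{\bar\lambda}(i,j)=R_\lambda(i,j^*)$. Now apply (a). ∎

For a pair $\nu=(\alpha,\beta)$ of nonnegative integers with $\alpha+\beta<N$, put
$$\omega_i(\nu,j)=\frac{[R_\lambda(i,j)=\alpha]\ [R_{\bar\lambda}(i,j)=\alpha]\ [R_{-\lambda}(i,j)=\beta]\ [\operatorname{Re}(\lambda(y_{ij}^2-1))\le0]}{N-\alpha-\beta}.$$
Each bracket is an atom. Encode pairs by binary strings of a fixed poly length, and put $\omega_i=0$ on all other strings.

By Lemma 12 and $\operatorname{Re}\lambda=1$, each element $x\in X_i$ has exactly one *name* $\nu$. For this $\nu$, the function $\omega_i(\nu,\cdot)$ is the uniform probability distribution on $\{j:y_{ij}=x\}$. If $\nu$ is not a name, then $\omega_i(\nu,\cdot)=0$.

A move in round $i$ is encoded by a string $b_i=(\nu_{i1},\dots,\nu_{in})\in\{0,1\}^\ell$. Define
$$\mathrm{Valid}_i(b_i)=\prod_{k\le n}\sum_{j\le N}\omega_i(\nu_{ik},j),$$
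$$\Psi_w(b_1,\dots,b_w)=\sum_{\mathbf j}\ [\operatorname{Re}(\lambda f_{\mathbf j})>0]\prod_{i,k}\omega_i(\nu_{ik},j_{ik}).$$
Both take values in $\{0,1\}$. The first says that $b_i$ names a point of $X_i^n$. The second says that all the $b_i$ are valid and that $f$ is positive at the named point. Thus (3) becomes a Boolean sentence whose quantifiers range over valid strings.

### Step 3. Removing the quantifiers

We use probabilistic polynomials over the integers, as in [Ta]. By Valiant and Vazirani [VV], one can efficiently sample a set $H\subseteq\{0,1\}^\ell$, given by affine equations over $\mathbb F_2$, that meets any fixed nonempty set in exactly one point with probability $\Omega(1/\ell)$.

Sample $H_1,\dots,H_r$ independently. For $i=w,\dots,1$ and a prefix $\mathbf b=(b_1,\dots,b_{i-1})$, define
$$\Psi_{i-1}(\mathbf b)=\begin{cases}\displaystyle 1-\prod_{t\le r}\Big(1-\sum_{b\in H_t}\mathrm{Valid}_i(b)\,\Psi_i(\mathbf b,b)\Big)&\text{if round $i$ is existential},\\[3mm] \displaystyle\prod_{t\le r}\Big(1-\sum_{b\in H_t}\mathrm{Valid}_i(b)\,\big(1-\Psi_i(\mathbf b,b)\big)\Big)&\text{if round $i$ is universal}.\end{cases}$$

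For each round and prefix, consider the true set of valid witnesses, or of valid counterexamples if the round is universal. There are at most $w2^{w\ell}$ such sets, and they do not depend on the $H_t$. For a suitable $r=O(w\ell^2)$, with probability at least $0.99$, every nonempty one meets some $H_t$ in exactly one point.

Assume this event. By downward induction on $i$, each displayed product is 1 if the corresponding set is empty and 0 otherwise. Hence
$$\Psi_0=[\Phi\text{ is true}].$$

The expression $\Psi_0$ is built from atoms and constants of modulus at most 1 by a bounded number of layers of exponential sums and poly-size products. As a polynomial in the atoms, it therefore has poly degree, and the sum of the absolute values of its coefficients is exponential.

### Step 4. Approximating the atoms

Let $\chi_\tau=[\tau\text{ is positive}]$. Then
$$\langle S,c\rangle=[T^c]\prod_{\tau\in S}(1-\chi_\tau+\chi_\tau T). \tag{7}$$
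Replace each $\chi_\tau$ by $A(\tau)/B(\tau)$, using Lemma 11 with parameters $k_0$ and $\mu$.

Each exact factor in (7) has coefficient $\ell_1$-norm 1, and it changes by at most $2^{1-\mu}$ in this norm. So the atom changes by at most $(1+2^{1-\mu})^N-1$. Let $\tilde\Psi$ be the result of making this replacement throughout $\Psi_0$. By the degree and coefficient bounds of Step 3, some $\mu=\mathrm{poly}$ ensures
$$|\tilde\Psi-\Psi_0|\le1/4. \tag{8}$$

### Step 5. One sum of products

Now replace the solutions $\zeta_j$ by vector variables $Y_j$. The tests become polynomials, and $\tilde\Psi$ becomes a rational function. Put
$$\Delta(Y)=\prod_{\text{all tests }\tau}B(\tau).$$
Permuting the $Y_j$ permutes the tests, and so does conjugating the coefficients. Hence $\Delta$ is symmetric and has rational coefficients. Its value $\Delta(\zeta)$ is real, because conjugation permutes the $\zeta_j$. It is nonzero by Lemma 11.

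Every approximate atom equals
$$\frac1\Delta\,[T^c]\prod_{\tau\in S}\big(B(\tau)-A(\tau)+A(\tau)T\big)\prod_{\tau\notin S}B(\tau).$$
This is a ΣΠ expression divided by $\Delta$, where for now we allow constants in $\mathbb Q(\sqrt{-1})$.

Apply the closure properties of §5 to the boundedly many layers of $\tilde\Psi$. Before each sum, multiply the summands by powers of $\Delta/\Delta$ so that their denominators agree. We obtain
$$\tilde\Psi=P/\Delta^d,$$
where $P$ is a ΣΠ expression and $d$ is poly. We may take $d$ even.

The rational function $\tilde\Psi$ is symmetric in $Y_1,\dots,Y_N$. To see this, note that a permutation $\sigma$ sends the approximation of $\omega_i(\nu,j)$ to that of $\omega_i(\nu,\sigma j)$, and sends $f_{\mathbf j}$ to $f_{\sigma\mathbf j}$. In $\mathrm{Valid}_i$ and $\Psi_w$, these indices are summed over their full range. The sets $H_t$ restrict only the names, never the indices. It follows that $P$ is symmetric too.

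Write
$$2P-\Delta^d=Q+\sqrt{-1}\,Q',$$
where $Q$ and $Q'$ have rational coefficients. Both are symmetric, so $Q(\zeta)$ and $Q'(\zeta)$ are real. Moreover, $Q$ is a ΣΠ expression with rational constants: replace $\sqrt{-1}$ by a new auxiliary variable $I$, and apply $\sum_e(-1)^e[I^{2e}]$.

By (8),
$$\Phi\text{ is true}\iff\operatorname{Re}\tilde\Psi(\zeta)>\tfrac12\iff Q(\zeta_1,\dots,\zeta_N)>0 .$$
Lemma 10 converts $Q(\zeta_1,\dots,\zeta_N)$ into a ΣΠ number. Lemma 9 decides its positivity with error at most $0.01$.

The construction runs in polynomial time for every choice of $\theta$ and the $H_t$, and the total error probability is at most $0.03$. Hence $\Sigma_w\mathbb R\subseteq\mathsf{BPP}^{\mathsf C_2\mathsf P}$ for every $w$. Finally, $\mathsf{BPP}^{\mathsf C_2\mathsf P}\subseteq\mathsf{PP}^{\mathsf C_2\mathsf P}=\mathsf C_3\mathsf P$. ∎

## 7. What remains open

Our bound uses two nested counting oracles, where Toda's theorem uses one. The inner oracle serves only to evaluate the exponential products in Lemma 9. We do not know whether $\mathsf{RPH}$, or even $\exists\mathbb R$, lies in $\mathsf{BPP}^{\mathsf{PP}}$.

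The hard games in Corollary 3 use absent-mindedness. The upper bound also holds for games without it, but we do not classify that case exactly.
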